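\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{prop}{PROPOSITION}
\newtheorem{lem}{LEMMA}

\newcommand{\F}{{\mathcal F}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Bb}{{\mathbb B}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\El}{{\mathsf E}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\curl}{\mathop{\rm curl}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand\infspec{{\rm inf\, spec\,}}

\begin{document}

\title{The ultraviolet exponent of the effective mass\\ in non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

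\begin{abstract}
A spinless electron of bare mass $m$ is coupled, with an arbitrary fixed charge, to the quantized radiation field with a sharp ultraviolet cutoff $\Lambda$. Its effective mass is shown to be $m(\Lambda/m)^{9/7+o(1)}$ as $\Lambda/m\to\infty$. This determines the exponent asked for by Hiroshima and Spohn. The result holds for the mass defined by the energy-momentum relation and for the mass defined by binding in a slowly varying potential. The best earlier result was a lower bound with the exponent $8/7$.
\end{abstract}

\section{Introduction}

An electron drags its radiation field along, and the more modes there are, the heavier it becomes. In the Pauli--Fierz model the ratio $M/m$ of effective to bare mass depends only on the charge and on $\Lambda/m$. Hiroshima and Spohn \cite{HS} (see also \cite{Sp}) asked for the exponent $\gamma$ in $M/m\approx(\Lambda/m)^\gamma$, which decides whether the mass can be renormalized. Perturbation theory gives conflicting answers. The first order suggests $\gamma=8\alpha/3\pi$, and the second order suggests $\gamma=1/2$.

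Lieb and Loss \cite{LL1} found that perturbation theory is already misleading for the self-energy. The electron does better by sitting in a bubble in which the fluctuations of the magnetic field are suppressed, and this gives an energy of order $\Lambda^{12/7}$. The constant was computed for product states by Bach and Hach \cite{BH}, and for the full model by Futakuchi \cite{F1}. Futakuchi \cite{F2} then proved $M/m\geq(\Lambda/m)^{8/7-\eps}$, which confirms the obstruction to mass renormalization foreseen in \cite{LL2}. That paper leaves open both the true exponent and any upper bound.

We show here that $\gamma=9/7$. In units of $1/\Lambda$ the bubble has radius $L\approx(\Lambda/m)^{1/7}$. The modes inside it are stiff and follow its motion almost without inertia, while the modes outside are hardly disturbed. The mass is carried by the modes in the wall, and there are about $L^2$ of them. Thus $M\approx\Lambda L^2$. This differs from the strongly coupled polaron \cite{LS2,BS,Br}, whose mass comes from the bulk of its cloud.

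Lieb and Seiringer \cite{LS} observed that the effective mass is a static quantity, which can be read off from the energies of localized states. They pass between the two descriptions by means of wave packets of ground states and the inequality $H\geq E(\Pp)$, where $\Pp$ is the total momentum. We use these tools to extend our bounds to the static mass, forming such wave packets in the position of the bubble. A position defined by a shallow level set of the field, together with Agmon estimates, was used before in \cite{F2}. There the wall is estimated by the volume of the whole bubble, and this leads to $8/7$.

Two things are new. One is a proof that the wall has volume $L^{2+o(1)}$, obtained by showing that the wave function locally solves an obstacle problem. The other is a proof that only the wall can carry momentum cheaply. Some remaining questions are listed in Section~\ref{sec:end}.

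\section{Definition of the Problem and Main Result}

Let $\hh$ be the real Hilbert space of divergence-free vector fields in $L^2(\R^3)$ whose Fourier transforms are supported in $|k|\leq\Lambda$. Let $\F$ be the bosonic Fock space over its complexification. On $L^2(\R^3)\otimes\F$ we consider
$$
H=\frac1{2m}\big(p-eA(x)\big)^2+H_f ,\qquad
A(x)=\sum_{j=1,2}\int_{|k|\leq\Lambda}\frac{\varepsilon_j(k)\big(e^{ikx}a_{k,j}+e^{-ikx}a^\dagger_{k,j}\big)}{(2\pi)^{3/2}\sqrt{2\omega}}\,dk ,
$$
with $\omega=|k|$ and $H_f=d\Gamma(\omega)$. Photons with $|k|>\Lambda$ are not coupled, and including them changes neither of the masses below.

The operator $H$ commutes with $\Pp=p+P_f$, where $P_f=d\Gamma(k)$. Let $E(P)$ be the bottom of the spectrum in the fiber $\Pp=P$. It is a continuous radial function. We write $E_0=\infspec H$. The \emph{dynamic mass} is defined by
\begin{equation}\label{dyn}
\frac1{2M}=\lim_{P\to0}\frac{E(P)-E(0)}{P^2}.
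\end{equation}
Lemma~\ref{l:pos} shows that the limit exists and that $E(0)=E_0$.

For the \emph{static mass} of \cite{LS}, take a real $V$ with $\hat V\in L^1$ such that $p^2/2m+V$ has a negative eigenvalue. Put $\Ee(\mu)=\infspec(p^2/2\mu+V)$ and define $\widetilde M$ by
$$
\Ee(\widetilde M)=\lim_{\kappa\to0}\kappa^{-2}\,\infspec\big(H-E_0+\kappa^2V(\kappa x)\big),
$$
along any sequence for which the limit exists.

\begin{thm}\label{t1}
For every fixed $e\neq0$,
\begin{equation}\label{MR}
\boxed{\ \lim_{\Lambda/m\to\infty}\frac{\ln(M/m)}{\ln(\Lambda/m)}=\frac97\ }
\end{equation}
The same is true for $\widetilde M$, uniformly in $V$ and in the sequence chosen.
\end{thm}

We use three known results.
\begin{enumerate}
\item[(1)] $H$ is self-adjoint on the domain of $p^2+H_f$, for every $e$ \cite{Hi2}.
\item[(2)] $E_0\leq C_e\,m(\Lambda/m)^{12/7}$ for large $\Lambda/m$ \cite{LL1,BH}.
\item[(3)] If $E(P)\geq E_0+P^2[2\mu(1+CP^2)]^{-1}$ for all $P$, with some $\mu$ and $C$, then $\widetilde M\leq\mu$. This is proved in \cite[Sect.~3]{LS}, using only $H\geq E(\Pp)$.
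\end{enumerate}

By scaling we can take $\Lambda=1$, and we define $L$ by $1/2m=L^7$. The value of $e$ affects only the constants below, and we set $e=1$. Thus
$$
H=-L^7D^2+H_f,\qquad D=\nabla-iA(x),\qquad E_0\leq CL^5 .
$$
We have to show that, for every small $\eps>0$ and all large $L$,
$$
L^{2-C\eps}\leq M,\ \widetilde M\leq L^{2+C\eps}.
$$
Section~\ref{sec:ineq} collects inequalities that hold for all states. They are used in Section~\ref{sec:wall} to find the shape of the bubble. The two bounds are proved in Sections~\ref{sec:geq} and~\ref{sec:leq}.

\smallskip\noindent\emph{Conventions.} We fix a small $\eps$ and take $L$ large. Constants $C,c$ that occur as factors may depend on $\eps$. Constants in exponents, and those marked by a star, do not. We put
$$
\eta=L^{-\eps^3},\qquad K=L^{\eps^2},\qquad s_j=L^\eps K^j\quad(0\leq j\leq J),
$$
with $\eta$, $K$ and $s_0$ rounded to powers of $2$. Here $s_J$ is the last scale below $L^{1-\eps}$, so $J\leq\eps^{-2}$. A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Open balls are denoted by $\Bb_r(y)$, and $[f]_\Bb$ is the root mean square of $|f|$ over $\Bb$.

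\section{Inequalities for States of Low Energy}\label{sec:ineq}

For $\Phi$ in the form domain of $H$ we write
$$
\Q=\Q(\Phi)=\la\Phi,(H-E_0)\Phi\ra,\qquad v=L^{7/2}\Phi .
$$
We regard $v$ as an $\F$-valued function of $x$, with pointwise norm $|v(x)|$. In the lemmas of this section $\|\Phi\|=1$, and $\la\,\cdot\,\ra$ is the expectation in $\Phi$.

Two representations of $\F$ are needed. In the first, $\F$ is the $L^2$ space of the Gaussian measure with covariance $(2\omega)^{-1}$. The fields $A$ and $B=\curl A$ are then smooth functions, and $\la H_f\ra=\frac12\|\nabla_A\Phi\|^2$, where $\nabla_A$ is the gradient along $\hh$. We write $A(f)=\int f\cdot A$. The words support, event and probability always refer to the variables $(x,A)$. For real Lipschitz functions with $\sum\chi_i^2=1$ we have the localization formula
\begin{equation}\label{ims}
\sum_i\Q(\chi_i\Phi)=\Q(\Phi)+\sum_i\la\Gamma(\chi_i)\ra,\qquad
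\Gamma(\chi)=L^7|\nabla_x\chi|^2+\tfrac12\|\nabla_A\chi\|^2 .
\end{equation}
We call the last sum the \emph{cost} of the partition.

The second representation diagonalizes the field $\El$ conjugate to $A$. There $\la H_f\ra=\frac12\|\omega\nabla_\El\Phi\|^2$. The unitary $e^{iA(f)}$ is a translation times a positive factor, so it preserves positivity \cite{Hi1}. The operators $iA(f)$, $iP_f$ and $D$ are real differential operators of first order. Write $\Phi=\varsigma\Phi^+$, where $\Phi^+$ is the pointwise modulus \emph{in this representation}. By the chain rule,
$$
D\Phi=\varsigma(D\Phi^++i\zeta),\qquad \omega\nabla_\El\Phi=\varsigma(\omega\nabla_\El\Phi^++i\zeta')
$$
with real $\zeta,\zeta'$. Hence
\begin{equation}\label{mod}
\Q(\Phi)=\Q(\Phi^+)+L^7\|\zeta\|^2+\tfrac12\|\zeta'\|^2,\qquad \Q(\Phi^+)\geq0 .
\end{equation}
In the same way, $\|A(f)\psi^+\|\leq\|A(f)\psi\|$ for $\psi\in\F$.

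\begin{lem}\label{l:pos}
We have $E(0)=E_0$ and, for integers $n$,
\begin{equation}\label{sub}
E(nP)-E_0\leq n^2\big(E(P)-E_0\big).
\end{equation}
The limit \eqref{dyn} exists and equals the supremum over $P\neq0$. For real vector fields $\xi\in C^\infty_c$ and $f\in L^2$,
\begin{gather}
|\im\la\xi v,Dv\ra|\leq\|\xi v\|\sqrt\Q,\label{cur}\\
|\la v,\xi\cdot B\,v\ra|\leq\big(\|v\curl\xi\|+2\big\||\xi|Dv\big\|\big)\sqrt\Q,\label{lon}\\
|\la A(x)\ra|\leq C\sqrt\Q,\qquad\la B(f)^2\ra\leq C\|f\|^2(\Q+1).\label{Bf}
\end{gather}
\end{lem}

\begin{proof}
The identity \eqref{mod} also holds in each fiber, with $\Phi^+$ in the fiber $P=0$. This gives $E(P)\geq E(0)$. The vector $\varsigma^n\Phi^+$, placed in the fiber $nP$, has $n\zeta$ and $n\zeta'$ in place of $\zeta$ and $\zeta'$. This gives \eqref{sub}. The statement about the limit follows from \eqref{sub} and continuity.

Since $\im\overline\Phi D\Phi=\Phi^+\zeta$, \eqref{cur} follows from \eqref{mod}. For \eqref{lon} we use $B=iD\times D$. It shows that the left side is $|\im\la D\times(\xi v),Dv\ra|$. Each term in this imaginary part contains exactly one factor $\zeta$.

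In the same way, $|\la A(f)\ra|\leq\|\omega^{-1}f\|\,\|\zeta'\|$ for $f\in\hh$. Here $f$ may depend on $x$ if we take the supremum of the norm. This gives the first part of \eqref{Bf}, and also $|\la B(f)\ra|^2\leq2\|f\|^2\Q$. For the second part, localize $B(f)/\|f\|$ to intervals of length two, which has a bounded cost, and apply the last inequality to each piece.
\end{proof}

The next lemma is a version, for arbitrary states, of the Falk--Bruch inequality \cite{FB,DLS}. Let $n_0=1/3\pi^2$ be the number of modes per unit volume, and let $\|\cdot\|_2$ denote the Hilbert--Schmidt norm of an operator.

\begin{lem}\label{l:sum}
Let $F:\hh\to L^2(\R^3;\R^3)$ satisfy $\|F\omega^{-1}\|_2<\infty$, and let $0<\kappa\leq1$.

(a) Let $\Pi'$ project onto the divergence-free fields with $|k|\leq1+\delta$, and put $\xi=\Pi'FA$. For real $\varphi\in C_c^\infty$,
$$
2\kappa|\im\la\varphi\xi v,Dv\ra|\leq\Q+\tfrac18\|F\|_2^2+\kappa^2\big(\|\varphi\xi v\|^2+n_0(1+\delta)^3\|\varphi v\|^2\big).
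$$

(b) Let $\|F\|\leq1$, and let $k_F(x)$ be the trace of the kernel of $F^*F$ at $(x,x)$. Then
$$
(1-\kappa/2)\la\|F\El\|^2\ra\leq\frac\Q\kappa+\frac{\|F\|_2}{\sqrt2}\Big(\int k_F|v|^2+\|F\|_2^2\Big)^{1/2}.
$$
\end{lem}

\begin{proof}
Let $z$ be white noise and $\chi_z(q)=\exp(\frac12\la z,q\ra-\frac14\|q\|^2)$. The mean of $\chi_z^2$ is $1$. With the weight $\chi_z(q)^2$, the variable $z$ is distributed as $q$ plus white noise.

For (a) we use the partition $\chi_z(FA)$, whose cost is $\frac18\|F\|_2^2$. By \eqref{cur}, each piece satisfies $\Q\geq2\im\la fv,Dv\ra-\|fv\|^2$. Take $f=\pm\kappa\varphi\Pi'z$ and average over $z$.

For (b) we use $\chi_z(tF\El)$ with $t>0$. On average, this adds to $A$ an independent centered Gaussian field with covariance $t^2F^*F/4$. The energy therefore rises by at most $\frac{t^2}4(\int k_F|v|^2+\|F\|_2^2)$. Conjugation by $e^{iA(g)}$ shows that $H-E_0\geq\El(g)-\frac12\|g\|^2$. With $g=\kappa t^{-1}F^*z$ we obtain
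$$
\Q+\frac{t^2}4\Big(\int k_F|v|^2+\|F\|_2^2\Big)\geq\Big(\kappa-\frac{\kappa^2}2\Big)\la\|F\El\|^2\ra-\frac{\kappa^2}{2t^2}\|F\|_2^2 .
$$
Now optimize over $t$.
\end{proof}

On scales below $L$, a state of low energy almost solves $D^2v=0$.

\begin{lem}\label{l:eq}
Let $0\leq\varphi\leq1$ be Lipschitz. Let $z$ be an $\F$-valued function supported in a ball of radius $L$, with $z,Dz\in L^2$. Then
\begin{align}
\|\varphi Dv\|&\leq C\big(\|v\nabla\varphi\|+L^{-1}\|\varphi v\|+\sqrt\Q\big),\label{cac}\\
|\la Dz,Dv\ra|&\leq C\|Dz\|\sqrt{\Q+1}+CL^{-2}\int|z||v| .\label{weak}
\end{align}
\end{lem}

\begin{proof}
Schwarz's inequality for the form of $H-E_0$ gives
\begin{equation}\label{schw}
\re\la\chi^2\Phi,(H-E_0)\Phi\ra\leq\sqrt\Q\,\la\chi^2\Phi,H\chi^2\Phi\ra^{1/2}.
\end{equation}
With $\chi=\varphi$ this yields \eqref{cac}.

Next let $E_*=E_0+L^5$. Let $\chi_k$ be the function of $H_f$ that rises linearly from $0$ at $kE_*$ to $1$ at $(k+\frac12)E_*$ and is constant elsewhere. Put $Y_k=\|\chi_kDv\|^2+\|\chi_kH_f^{1/2}\Phi\|^2$. An annihilation operator shifts $H_f$ by $\omega\leq1$. Hence, for $2\leq k\leq6$, the commutators of $D$ with $\chi_k$ and $\chi_k^2$ have their range where $\chi_{k-1}=1$, and they have norm $O(L^{-5/2})$. Moreover,
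$$
\|[D,\chi_k^2]v\|\leq CL^{7/2}E_*^{-1}\|\chi_{k-1}H_f^{1/2}\Phi\|\leq CL^{-3/2}Y_{k-1}^{1/2}.
$$
Also $E_0\|\chi_k\Phi\|^2\leq Y_k/2$. Thus \eqref{schw} gives $Y_k\leq C\Q+CL^{-3/2}Y_{k-1}$. Since $Y_1\leq E_0+\Q$, we find $Y_5\leq C(\Q+1)$.

Let $z'=(1-\chi_6)z$. The diamagnetic and Poincar\'e inequalities give $\|z\|\leq CL\|Dz\|$. Therefore $|\la D(z-z'),Dv\ra|\leq C\|Dz\|Y_5^{1/2}$ and $\la z',Hz'\ra\leq CL^7\|Dz\|^2$. Finally,
$$
\la Dz',Dv\ra=L^{-7/2}\la z',(H-E_0)\Phi\ra-L^{-7}\la(H_f-E_0)z',v\ra .
$$
Schwarz's inequality bounds the first term, and $H_f\leq7E_*$ on $z'$ bounds the second.
\end{proof}

We measure the magnetic field by its fluxes through the three unit circles with center $y$ that are parallel to the coordinate planes. Let $d(y)$ be the distance from the vector of these fluxes to $2\pi\mathbb Z^3$. The use of Hardy's inequality in the next proof follows \cite{LL1}, and the bound on circles is that of \cite{LW}.

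\begin{lem}\label{l:flux}
For every smooth $A$, every scalar function $\psi$ and $s\geq1$,
\begin{equation}\label{ring}
\int d^2|\psi|^2\leq C\|D\psi\|^2,\qquad\int[d]^2_{\Bb_s(x)}|\psi(x)|^2dx\leq Cs^2\|D\psi\|^2 .
\end{equation}
For $s\geq1/\eta$,
\begin{equation}\label{hardy}
\big\la[1/d]^2_{\Bb_s(y)}\big\ra\leq C\big(1+[v]_{\Bb_{2s}(y)}+s^{-3}\Q\big).
\end{equation}
\end{lem}

\begin{proof}
On a unit circle with flux $\theta$, the magnetic Laplacian is at least $\mathrm{dist}(\theta/2\pi,\mathbb Z)^2$. Integrate this over the centers. Both parts of \eqref{ring} follow, because $d$ is bounded and a translation by $h$ changes $|\psi|$ by at most $|h|\,\|D\psi\|$ in $L^2$.

Choose $f_1,f_2,f_3\in\hh$ with $\hat f_i\in C_c^\infty(0<|k|<1)$ whose circulations along the three circles around $0$ form the unit matrix. The operators $\El(f_i(\cdot-z))$ are canonically conjugate to the fluxes at $z$. Hardy's inequality in $\R^3$ gives
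$$
\sum_i\El(f_i(\cdot-z))^2\geq c\,d(z)^{-2}-C.
$$
Apply Lemma~\ref{l:sum}(b), with $\kappa=1$ and with $F\El$ a small multiple of these three fields, restricted to $z\in\Bb_s(y)$. Here $\|F\|_2^2\leq Cs^3$, and $k_F$ is bounded and is negligible outside $\Bb_{2s}(y)$.
\end{proof}

Finally, we turn energy estimates into probabilities, in the manner of Agmon \cite{Ag}. Call a normalized $\Psi$ \emph{almost stationary} if
\begin{equation}\label{stat}
\Q(\chi\Psi)\leq2\|\chi\Psi\|^2+2\la\Psi,\Gamma(\chi)\Psi\ra+e^{-L}
\end{equation}
for all real Lipschitz $\chi$ with $|\chi|\leq1$. By the localization identity, this is the case if
\begin{equation}\label{weyl}
\|(H-E')\Psi\|\leq e^{-2L}\quad\text{for some }E'\leq E_0+1 .
\end{equation}

\begin{lem}\label{l:ag}
Let $\Psi$ be almost stationary. Let $0\leq\chi_0\leq1$ be equal to $1$ w.o.p., with $\Gamma(\chi_0)\leq L^C$, and let $\Gamma(q)\leq\ell^2\leq L^C$. Suppose that every normalized state supported in $\{\chi_0\neq0,\ q\geq1\}$ has $\Q\geq3+\ell^2/\eta$. Then $q\leq5/4$ w.o.p.
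\end{lem}

\begin{proof}
Take $k$ nested cutoffs $\chi_i(q)$ that rise from $0$ to $1$ inside $[1,5/4]$. Put $p_i=\|\chi_0\chi_i\Psi\|^2$. By \eqref{stat}, $(1+\ell^2/\eta)p_{i+1}\leq C_k\ell^2p_i$ up to a negligible term. Thus each step gains a factor $C_k\eta$, and $k$ is arbitrary.
\end{proof}

\section{The Wall of the Bubble}\label{sec:wall}

With an absolute constant $C_0$, fixed in Section~\ref{ss:good}, define
$$
w_s(y)=\eta^{-C_0}s\,[d]_{\Bb_s(y)},\qquad \Dd_j=\{y\in\Bb_{L^6}(x):\ w_{s_j}(y)\leq1\}.
$$
The set $\Dd_j$ is the part of the bubble at depth at least $s_j$. The map from $A$ to the fluxes is bounded on $L^2$, so
\begin{equation}\label{lipw}
\Gamma(w_s(y))\leq C\eta^{-2C_0}/s .
\end{equation}

\begin{prop}\label{p1}
Let $\Psi$ be normalized and satisfy \eqref{weyl}. Then the following hold w.o.p., uniformly in $\Psi$.
\begin{enumerate}
\item[(a)] Within distance $s_j$ of $\Dd_j$, we have $|B|\leq1/s_j$ and $w_{s_i}\leq\eta$ for all $i<j$.
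\item[(b)] $\Dd_0\subset\Bb_{L^{1+4\eps}}(x)$.
\item[(c)] $\mathrm{dist}(x,\Dd_j)\leq L^{3\eps}s_j$ for all $j\leq J$.
\item[(d)] $\Dd_0\setminus\Dd_j$ can be covered by $L^{2+C\eps}s_j^{-2}$ balls of radius $s_j$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We first reduce to a bounded region. Let $f_a(x)$ be a multiple of $e^{-|x-a|/L^9}$, with $\int f_a^2\,da=1$. Then $\Gamma(f_a)\leq L^{-11}f_a^2$. Except for a set of $a$ of total weight $e^{-2L}$, we have $\|f_a(H-E')\Psi\|\leq e^{-L}\|f_a\Psi\|$. For the remaining $a$, the state $f_a\Psi/\|f_a\Psi\|$ is almost stationary. The total probability of $|x-a|>L^{10}$ is negligible.

After a translation, it therefore suffices to treat an almost stationary $\Psi$ on the event $|x|\leq L^{10}$. All points below lie in $\Bb_{L^{12}}(0)$.

\subsection{Quiet balls}

Let $N=\lceil100\eps^{-3}\rceil$. Let $\G_0$ be the event that $B$ and its derivatives up to order $N$ are bounded by $2/\eta$ on $\Bb_{L^{20}}(0)$. By \eqref{Bf}, Sobolev's inequality on unit balls and Lemma~\ref{l:ag}, $\G_0$ holds w.o.p., even with $5/4$ in place of $2$.

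Let $\phi$ be smooth, radial and supported in the unit ball, with integral one and with vanishing moments of orders $1,\dots,N$. Put $\phi_t=t^{-3}\phi(\cdot/t)$, and scale other kernels in the same way. By Newton's theorem, $\phi-\phi_2=\Delta\rho$ with $\rho$ supported in $\Bb_2(0)$. For dyadic $t$ set
$$
b_t=-\sum_{t'<t\ \rm dyadic}t'^{\,2}\rho_{t'}*B .
$$
Then
\begin{equation}\label{dec}
a_t:=A-\phi_t*A=\curl b_t,\qquad B=\phi_t*B-\Delta b_t .
\end{equation}
On $\G_0$, the terms with $t'<\eta^6$ contribute $O(L^{-100})$ to $b_t$ and its first two derivatives.

For $s\geq\eta^5$ put $\beta_t=\eta^2s^{-1}(1+t)^{-3/2}$ and
$$
\nu_s(y)=\sup\big\{|\kappa_t*B(z)|/\beta_t:\ \kappa\in\{\phi,\rho,\partial_i\rho\},\ \ \eta^6\leq t\leq\eta s\text{ dyadic},\ \ z\in\Bb_s(y)\big\}.
$$
Since $\|\nabla_A(\kappa_t*B)\|\leq C(1+t)^{-5/2}$, we have $\Gamma(\nu_s)\leq C\eta^{-4}s^2$. On $\G_0$ we have $\nu_s<1$ for $s\leq\eta^4$.

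Call $\Bb_s(y)$ \emph{quiet} if $\nu_s(y)\leq2$. On such a ball, for $\eta^6\leq t\leq\eta s$,
\begin{equation}\label{quiet}
|\phi_t*B|\leq C\beta_t,\qquad|b_t|\leq Ct^2\beta_t,\qquad|B|+|\nabla b_t|\leq C\eta^2/s .
\end{equation}
Suppose that a ball of radius $\ell\leq Cs$ is covered by quiet balls of radius $s$. Let $g$ be the integral of $\phi_t*A$ along the rays from its center. Then $g$ is linear in $A$, and
\begin{equation}\label{gauge}
\tilde A:=A-\nabla g=a_t+A',\qquad|A'|\leq Cs\beta_t .
\end{equation}
With $t$ of order $\eta s$, this gives $|\tilde A|\leq C\eta/\ell$.

\subsection{A Harnack inequality and its consequence}

\begin{lem}\label{l:har}
Let $\eta^6\leq\ell\leq\eta L$ and $\|\Phi\|=1$. Suppose that $|A-\nabla g|\leq C\eta/\ell$ in $\Bb_\ell(y)$ on the support of $\Phi$, with $g$ linear in $A$. Suppose also that $U:=[v]_{\Bb_{\ell/2}(y)}\geq\eta^{-5}\sqrt{\Q+1}$.

(a) Let $\theta\leq1/8$ be bounded below independently of $L$. Every ball $\Bb\subset\Bb_{(1-2\theta)\ell}(y)$ of radius $\theta\ell$ satisfies $[v]_\Bb\geq c_*\theta\,[v]_{\Bb_{\theta\ell}(y)}$.

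(b) For $z\in\Bb_{\ell/2}(y)$ and $\eta^6\leq t\leq\eta^{1/10}\ell/8$,
$$
cU\leq[v]_{\Bb_t(z)}\leq CU,\qquad t\,[Dv]_{\Bb_t(z)}\leq C\eta^{1/10}U .
$$
\end{lem}

\begin{proof}
By \eqref{mod} it suffices to prove the bounds for $\Phi^+$. We write $v$ for $L^{7/2}e^{-ig}\Phi^+$. This function is non-negative in the $\El$-representation. With $\tilde A=A-\nabla g$, it satisfies
\begin{equation}\label{small}
|\tilde A(x)v(x')|\leq C\eta\ell^{-1}|v(x')|\qquad\text{for }x,x'\in\Bb_\ell(y).
\end{equation}
Let $\|v\|_r$ be the $L^2$ norm on $\Bb_r(y)$. For $r\geq\ell/2$ it lies between $L^{-1}$ and $L^{7/2}$. Hence, among a bounded number of equally spaced radii in $[(1-\theta)\ell,\ell]$, there are three consecutive ones $r_1<r_2<r_3$ with $\|v\|_{r_3}\leq\eta^{-1/4}\|v\|_{r_1}$. Put $T=\|v\|_{r_3}/\ell$. Then $T\geq\eta^{-1}\sqrt{\Q+1}$, and $\|\nabla v\|_{r_2}\leq CT$ by \eqref{cac}.

Let $h$ be the harmonic function in $\Bb_{r_2}(y)$ with the boundary values of $v$, and let $z=v-h$. Poisson's formula and \eqref{small} bound $|\tilde Ah|$ by $C\eta/\ell$ times the harmonic extension of $|v|$. Hence $\|\tilde Az\|\leq C\eta T$. By \eqref{weak},
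$$
\|\nabla z\|^2=\la\nabla z,\nabla v\ra\leq C\eta T^2 .
$$
In particular $\|v\|_{r_1}\leq2\|h\|_{r_1}$.

Since $h\geq0$, Harnack's inequality holds for $h$ pointwise in $\El$, and hence for $|h|$. It follows that, on $\Bb_{r_2}(y)$,
$$
[z]+\ell\,[\nabla z]\leq C\eta^{1/4}|h(y)| .
$$
Part (a) now follows from Harnack's lower bound $|h(x)|\geq\frac14(1-|x-y|/r_2)|h(y)|$ and the corresponding upper bound near $y$.

We also find $cU\leq[v]\leq CU$ and $\ell[\nabla v]\leq CU$ on every ball in $\Bb_{3\ell/4}(y)$ of radius at least $\eta^{1/10}\ell/2$. For (b), apply this to a chain of concentric balls, the last ratio of radii being $\eta^{1/10}$. The number of steps is bounded, so the condition on $T$ persists.
\end{proof}

The next lemma says that $|v|$ grows at most quadratically away from a place where the field is not quiet. It excludes a hard wall, near which the growth would be linear with a large slope.

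\begin{lem}\label{l:wall}
Let $\eta^5\leq s\leq L^{1-\eps/3}$, and let $\Phi$ be supported in $\G_0\cap\{\nu_s(y)\geq1\}$. Then
$$
[v]^2_{\Bb_{10s}(y)}\leq\eta^{-C}s^2\Q_s(\Phi),\qquad\Q_s(\Phi):=\Q(\Phi)+(1+\eta^{-5}s^2)\|\Phi\|^2 .
$$
\end{lem}

\begin{proof}
Let $N_s$ be the best constant in place of $\eta^{-C}$. It is zero for $s\leq\eta^4$. We shall show, for any fixed small $\theta$, that
\begin{equation}\label{rec}
N_s\leq C_*N_{\theta s}+\eta^{-C}.
\end{equation}
This suffices, because $C_*^{\ln L/\ln(1/\theta)}\leq1/\eta$ if $\theta$ is small enough, depending on $\eps$.

Cover $\Bb_{200s}(y)$ by a bounded number of balls $\Bb_{\theta s}(y_i)$. At a cost $C\eta^{-4}s^2\|\Phi\|^2$ we split $\Phi$ into pieces such that, on each piece, every $y_i$ is labelled either quiet ($\nu_{\theta s}\leq2$) or noisy ($\nu_{\theta s}\geq1$). The sum of $\Q_{\theta s}$ over the pieces is at most $\Q_s(\Phi)$. We can therefore treat one piece at a time, and we normalize it.

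\emph{Case 1: some $y_i\in\Bb_{50s}(y)$ is noisy.} For $z\in\Bb_{10s}(y)$, let $y_i$ be the nearest noisy center, at distance $r\leq60s$. We claim that
$$
[v]_{\Bb_{\theta s}(z)}\leq C_*\theta^{-1}[v]_{\Bb_{10\theta s}(y_i)}+C\eta^{-5}\sqrt{\Q+1}.
$$
If $r\leq9\theta s$, this holds by inclusion. Otherwise $\Bb_{r-\theta s}(z)$ is covered by quiet balls, and the claim follows from Lemma~\ref{l:har}(a). The first term on the right is at most $C_*s\sqrt{N_{\theta s}\Q_{\theta s}}$. This gives \eqref{rec}.

\emph{Case 2: all $y_i\in\Bb_{50s}(y)$ are quiet.} By \eqref{dec}, the bounds \eqref{quiet} then hold on $\Bb_{40s}(y)$ for all $t\leq\eta s$, with constants depending on $\theta$.

Let $q_1,\dots,q_n$ be the components of $\pm2\kappa_t*B(z)/\beta_t$, with $z$ in a fine grid in $\Bb_s(y)$ and $n\leq L^C$. Then $\max q_i\geq1$. Take the partition with $\chi_i$ proportional to $(q_i-\frac12)_+^k$, where $k=\lceil\ln n\rceil$. By H\"older's inequality its cost is at most $C\eta^{-4}s^2\ln^2L$, which $\Q_s$ also absorbs. We may therefore assume that $B(\xi)\geq\beta_t/4$ on the support of $\Phi$, where $\xi$ is one kernel $\kappa_t(z-\cdot)$ times a unit vector. We may also assume that Lemma~\ref{l:har}(b) applies with $\ell=40s$, since otherwise there is nothing to prove.

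Let $\varrho(x,A)=L^7|\Phi(x,A)|^2$, and let $\bar\varrho(A)$ be its mean over $\Bb_{2t}(z)$. Integrals are now over $x$ and $A$. By \eqref{dec},
$$
\int\varrho\,\xi\cdot B\geq c\beta_tU^2+\int(\varrho-\bar\varrho)\,\xi\cdot(\phi_t*B-\Delta b_t).
$$
Put $\mu=\xi\cdot b_t$ and integrate by parts. The last integral becomes $\int\nabla\mu\cdot\nabla\varrho$ plus terms in which $b_t$ is not differentiated. By \eqref{quiet}, Poincar\'e's inequality and Lemma~\ref{l:har}(b), those terms are $O(\eta^{1/10}\beta_tU^2)$. Next,
$$
\tfrac12\int\nabla\mu\cdot\nabla\varrho=\re\la D(\mu v),Dv\ra-\la Dv,\mu Dv\ra,
$$
with $|\mu|\leq C\beta_t/t$ and $|\nabla\mu|\leq t^{-4}$. By \eqref{weak} and Lemma~\ref{l:har}(b), the right side is $O(\eta^{1/10}\beta_tU^2+t^{-5/2}U\sqrt{\Q+1})$.

On the other hand, \eqref{lon} gives $\int\varrho\,\xi\cdot B\leq Ct^{-5/2}U\sqrt\Q$. Hence
$$
U\leq C\beta_t^{-1}t^{-5/2}\sqrt{\Q+1}\leq\eta^{-C}s\sqrt{\Q+1},
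$$
and \eqref{rec} follows.
\end{proof}

\subsection{Small fluxes imply quietness}\label{ss:good}

Let $s$ be dyadic, with $L^{\eps/2}\leq s\leq L^{1-\eps/2}$. Consider a normalized state supported in $\G_0$ on which $w_s(y)\leq4$ and $\nu_{4s}(y)\geq1$. Jensen's inequality, \eqref{hardy} and Lemma~\ref{l:wall} give
$$
\eta^{-2C_0}s^2\leq\eta^{-C}s\sqrt{\Q+s^2}+Cs^{-3}\Q .
$$
We fix $C_0$ so large that this forces $\Q\geq\eta^{-6}s^2$.

Apply Lemma~\ref{l:ag} to $q=\min\{\nu_{4s}(y),5-w_s(y)\}$, for $y$ in a grid of mesh $L^{-C}$. On $\G_0$, the values of $q$ on this grid determine it everywhere to within $1/4$. We conclude that, w.o.p.,
\begin{equation}\label{wnu}
w_s(y)\leq3\ \Longrightarrow\ \nu_{4s}(y)\leq2\qquad\text{for all such $s$ and all $y$.}
\end{equation}
Let $\G$ be the intersection of this event with $\G_0$. Because of the room left in the thresholds, $\G$ supports a cutoff $\chi_0$ of the kind required in Lemma~\ref{l:ag}.

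In the other direction, \eqref{quiet} shows that
\begin{equation}\label{nuw}
\nu_s(y)\leq2\ \Longrightarrow\ w_t(z)\leq\eta\qquad\text{for }t\leq2\eta^{C_0}s,\ \ |z-y|\leq s/2 .
\end{equation}

\subsection{The obstacle problem}

\begin{lem}\label{l:obs}
There is an absolute constant $C_1$ with the following property. Fix $y$ and $j<J$, and put $s=s_j$ and $R=\eta^{-C_1}Ks$. Then, w.o.p., the conditions $w_s(y)\leq2$ and $w_{Ks}(y)\geq1/2$ imply:
\begin{enumerate}
\item[(i)] $w_{Ks}(z)\leq1$ for some $z$ with $|z-y|\leq R$;
\item[(ii)] $\{w_s=1\}\cap\Bb_R(y)$ can be covered by $\eta^{-C}K^2$ balls of radius $s$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: freezing the slow variables.} Let $t$ be dyadic of order $s^{0.9}$, and write $a=a_t$, $b=b_t$. Put $\sigma=s^{0.95}$ and $\delta=L^{-\eps/100}$. Let $\varphi_x=\varphi((\cdot-x)/\sigma)$, where $0\leq\varphi\leq1$ is a fixed radial bump in the unit ball. Define
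$$
\mathcal N=\int\varphi_x^2,\qquad W(x)=\mathcal N^{-1}\int\varphi_x^2|a|^2 .
$$
Let $Z(A)$ be the vector with components $s^{1.01}W(x)^{1/2}$ and $100\,w_r(x)$. Here $x$ runs over a grid of mesh $s^{0.94}$ in $\Bb_{K^2s}(y)$, and $r$ runs over the dyadic numbers in $[s/K,K^2s]$. There are at most $K^Cs^{0.18}$ components, and each has $\Gamma\leq K^Cs^{-0.83}$. A partition into the cells $|Z-n|_\infty\leq1$, with $n$ an integer vector, therefore costs less than $1$.

Let $\mathcal Z$ be the set of $n$ whose cell, intersected with $\G$, supports a normalized state with $\Q\leq5$. A normalized state supported in $\G\cap\{\mathrm{dist}_\infty(Z,\mathcal Z)\geq2\}$ must then have $\Q\geq4$. By Lemma~\ref{l:ag}, $\mathrm{dist}_\infty(Z,\mathcal Z)\leq3$ w.o.p.

It thus suffices to prove (i) and (ii) for a fixed field $A_0\in\G$ for which there is a normalized $\Phi$, with $\Q\leq5$, supported in $\G\cap\{|Z-Z(A_0)|_\infty\leq4\}$. We work with this $\Phi$ from now on. By \eqref{wnu} and \eqref{quiet}, the grid is fine enough that $\min\{w_r,3\}$ differs from its value at $A_0$ by at most $1/10$, at all points of $\Bb_{3R}(y)$.

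\emph{Step 2: the size of $v$.} For $|z-y|\leq3R$, let $r(z)$ be the largest dyadic $r\in[s/K,K^2s]$ with $w_r(z)\leq2$ for the field $A_0$. Let $\Omega$ be the set where such an $r$ exists. Since $w_{Ks}(y)\geq1/2$, \eqref{wnu} and \eqref{nuw} give $r(z)\leq\eta^{-C_0}R$.

Fix $z\in\Omega$ and write $r=r(z)$ and $U=[v]_{\Bb_{2r}(z)}$. On the support of $\Phi$ the ball $\Bb_{4r}(z)$ is quiet. The ball of radius $\eta^{-C_0}r$ is not quiet, by \eqref{nuw}, because $w_{2r}(z)\geq1$. Hence \eqref{hardy} and Lemma~\ref{l:wall} give
\begin{equation}\label{size}
\eta^{-1}r^2\leq U\leq\eta^{-C}r^2 ,
\end{equation}
with $C$ independent of $C_1$.

\emph{Step 3: the local law.} We pass to the gauge \eqref{gauge} on $\Bb_{4r}(z)$, with our present $t$, and keep the name $v$. By \eqref{quiet},
\begin{equation}\label{sizes}
|a|\leq K^Cs^{-1},\qquad|b|\leq K^Cs^{-0.55},\qquad|A'|\leq K^Cs^{-1.35}.
\end{equation}
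For $x\in\Bb_r(z)$ put
$$
\bar v(x)=\mathcal N^{-1}\int\varphi_x^2v,\qquad\tau(x)=\sigma[\nabla v]_{\Bb_{2\sigma}(x)}/U .
$$
Lemma~\ref{l:har}(b) shows that $\tau\leq1$ and $cU\leq|\bar v|\leq CU$. By \eqref{cac}, $[\tau]_{\Bb_r(z)}\leq C\sigma/r\leq\delta$. By Poincar\'e's inequality, $[v-\bar v(x)]_{\Bb_{2\sigma}(x)}\leq C\tau U$.

We write $\mathrm{err}$ for any quantity bounded by $K^C(\delta+\tau(x))$. Let $W_0$ be the value of $W$ at $A_0$. Step 1 and \eqref{sizes} give $W=W_0+s^{-2}\mathrm{err}$ on the support of $\Phi$. We claim that
\begin{equation}\label{law}
|\bar v(x)|\,W_0(x)=c_0+\mathrm{err},\qquad c_0=n_0/\sqrt8 .
\end{equation}

For the upper bound, use Lemma~\ref{l:sum}(a) with $\varphi_x$ and $FA=\curl(\varphi_xb)$. Then $\|F\|_2^2=\mathcal N(n_0+\mathrm{err})$. Since $\hat\varphi$ decays rapidly and $\delta\sigma\geq L^{\eps/2}$, the operator $(1-\Pi')F\omega^{-1}$ has negligible Hilbert--Schmidt norm into $H^2$. By \eqref{Bf} we may therefore replace $\xi$ by $FA$. Now
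$$
\varphi_x\xi=\curl(\varphi_x^2b)-\varphi_x\nabla\varphi_x\times b .
$$
An integration by parts gives $|\im\la\varphi_x\xi v,\nabla v\ra|\leq C\mathcal N U^2\sigma^{-2}\sup|b|$. Together with \eqref{sizes}, this shows that
$$
|\im\la\varphi_x\xi v,Dv\ra|=\mathcal N|\bar v|\big(|\bar v|W_0+\mathrm{err}\big).
$$
The choice $\kappa=1/(\sqrt8|\bar v|)$ yields $|\bar v|W_0\leq c_0+\mathrm{err}$.

For the lower bound, use Lemma~\ref{l:sum}(b) with $\kappa=\delta$ and $F=\varphi_x\Pi''$. Here $0\leq\Pi''\leq1$ is a radial multiplier, smooth on the scale $\delta$, supported in $0<|k|<1$, and equal to $1$ for $\delta\leq|k|\leq1-\delta$. Then $k_F$ is bounded, it is negligible outside $\Bb_{2\sigma}(x)$, and $\int k_F=\mathcal N(n_0+\mathrm{err})$. Hence
$$
\la\|F\El\|^2\ra\leq\mathcal N|\bar v|\big(n_0/\sqrt2+\mathrm{err}\big).
$$
The commutator of $\varphi_xa$ and $F\El$ has trace $i\mathcal N(n_0+\mathrm{err})$. The uncertainty principle thus gives $\la\|\varphi_xa\|^2\ra\la\|F\El\|^2\ra\geq\frac14\mathcal N^2(n_0^2+\mathrm{err})$. This proves \eqref{law}.

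\emph{Step 4: the equation.} Apply \eqref{weak}, in the present gauge, to the test function $\mathcal N^{-1}\varphi_x^2\psi$. Here $\psi\in\F$ is any unit vector supported on the same set of fields as $\Phi$. The right side of \eqref{weak} is $O(\sigma^{-5/2}+L^{-2}U)$. On the left side, the terms linear in $a=\curl b$ are $O(U\sigma^{-2}\sup|b|)$, after an integration by parts. The terms containing $A'$ are $O(U\sigma^{-1}\sup|A'|)$. All these are of type $\mathrm{err}$, so
$$
\Delta\bar v=W_0\bar v+\mathrm{err}=c_0\bar v/|\bar v|+\mathrm{err}.
$$

The Dirichlet Green operator of $\Bb_r(z)$ maps a function $f$ to one bounded by $Cr^2[f]$. Near $\bar v$, the map $u\mapsto u/|u|$ has Lipschitz constant $C/U\leq C\eta/r^2$. By the contraction principle there is an $\F$-valued solution of
\begin{equation}\label{obst}
\Delta u=c_0\,u/|u|\quad\text{in }\Bb_r(z),\qquad|u-\bar v|\leq K^C\delta s^2 .
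\end{equation}
Interior estimates give $|\nabla^ku|\leq C_kUr^{-k}$ on $\Bb_{3r/4}(z)$.

Equation \eqref{obst} is the vector-valued obstacle problem studied in \cite{ASUW}. The remaining argument adapts the classical bound on the measure of a free boundary \cite{Ca}. The equation implies
$$
\Delta|u|\geq c_0,\qquad|\nabla u|^2=\tfrac12\Delta|u|^2-c_0|u| .
$$
Since the norm is convex, it also implies $\re\la\partial_iu,\Delta\partial_iu\ra\geq0$. Therefore
$$
\Delta\sqrt{s^2+|\nabla u|^2}\geq\frac{s^2|\nabla^2u|^2}{(s^2+|\nabla u|^2)^{3/2}}\geq\frac{c_0^2s^2}{3(s^2+|\nabla u|^2)^{3/2}}.
$$

We now remove the dependence on $z$ and on the gauge. Let $\mathsf u^2$ be the convolution of $|v|^2$ with a positive mollifier of width $\delta^{1/10}s$. The mean of $\big||v|^2-|u|^2\big|$ over $\Bb_r(z)$ is at most $K^C\delta s^4$. Hence, on $\Bb_{r/2}(z)$,
$$
\big|\nabla^k(\mathsf u^2-|u|^2)\big|\leq K^C\delta^{1/10}s^{4-k},\qquad k\leq4 .
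$$
For small $\eps$, the factor $\delta^{1/10}$ beats all the powers of $K$ that occur. Put $G^2=s^2+\frac12\Delta\mathsf u^2-c_0\mathsf u$. We obtain, in a neighborhood of $\Omega$,
\begin{equation}\label{subh}
\Delta\mathsf u\geq c_0/2,\qquad\Delta G\geq c_0^2s^2/(4G^3).
\end{equation}
Moreover, by \eqref{size},
\begin{equation}\label{size2}
r^2\leq\mathsf u\leq\eta^{-C}r^2,\qquad G^2-s^2\leq\eta^{-C}r^2\qquad\text{on }\Bb_{r/2}(z).
\end{equation}

\emph{Step 5: conclusion.} At a point of $\partial\Omega$ inside $\Bb_{3R}(y)$ we have $r\leq\eta^{-C_0}s/K$, by \eqref{wnu} and \eqref{nuw}. There, both $\mathsf u$ and $G^2-s^2$ are less than $s^2/2K$.

The function $\mathsf u(z)-c_0|z-y|^2/12$ is subharmonic in $\Omega$, and it is at least $s^2$ at $y$. Its maximum over $\Omega\cap\{|z-y|\leq R\}$ is therefore attained on the sphere $|z-y|=R$. At that point \eqref{size2} gives $r\geq\eta^CR\geq\eta^{-C_0}Ks$, if $C_1$ is large enough. Now \eqref{nuw} gives (i).

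Let $G_0=s\sqrt{1+1/K}$. The function $(G-G_0)_+$ vanishes near $\partial\Omega$, and we extend it by zero. It is subharmonic in $\Bb_{3R}(y)$ and bounded by $\eta^{-C}R$. Testing it with a cutoff on the scale $R$, and using \eqref{subh}, we find
\begin{equation}\label{area}
\int_{\Omega\cap\Bb_{2R}(y)\cap\{G>G_0\}}s^2G^{-3}\leq\eta^{-C}R^2 .
\end{equation}
If $w_s(z)=1$, then $s\leq r(z)\leq\eta^{-C_0}s$ and $\Bb_s(z)\subset\Omega$. Since $|\Delta u|=c_0$ and $|\nabla^2u|\leq\eta^{-C}$, we have $|\nabla u|\geq cs$ on a ball of radius $\eta^Cs$ inside $\Bb_{s/2}(z)$. Thus $\Bb_{s/2}(z)$ contributes at least $\eta^Cs^2$ to \eqref{area}. Taking a maximal $s$-separated set of such points gives (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{p1}}

Part (a) follows from \eqref{wnu}, \eqref{nuw} and \eqref{quiet}.

Apply Lemma~\ref{l:obs} for all $j<J$ and all $y$ in a fine grid. Iteration of (i) shows that
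\begin{equation}\label{chain}
w_{s_0}(y)\leq1\ \Longrightarrow\ w_{s_j}(z)\leq1\ \text{ for some $z$ with }|z-y|\leq4\eta^{-C_1}s_j .
\end{equation}

For (b), apply Lemma~\ref{l:ag} to $q=\min\{3-w_{s_J}(y),\,|x-y|L^{-1-3\eps}\}$. Here $\Gamma(q)\leq L^{5-6\eps}$. A normalized state supported in $\{q\geq1\}$ has $v=0$ on $\Bb_{2s_J}(y)$, so \eqref{hardy} gives $\Q\geq s_J^5$. Thus, w.o.p., every point with $w_{s_J}\leq1$ is within $2L^{1+3\eps}$ of $x$. Together with \eqref{chain}, this gives (b).

For (c), take $q=2\inf_y\big(w_{s_0}(y)+|y-x|s_0^{-3}\big)$. Then $\Gamma(q)\leq CL^7s_0^{-6}$. On $\{q\geq1\}$ we have $w_{s_0}(x)\geq1/2$, and \eqref{ring} gives $\Q\geq c\eta^{2C_0}L^7s_0^{-4}-E_0$. By Lemma~\ref{l:ag}, $\mathrm{dist}(x,\Dd_0)\leq s_0^3$ w.o.p. Together with \eqref{chain}, this gives (c).

For (d), let $n_j$ be the number of balls of radius $s_j$ needed to cover $\mathcal S_j=\Dd_j\cap\{w_{s_j}=1\}$. By \eqref{chain} and continuity, $\Dd_0\setminus\Dd_j$ lies within $4\eta^{-C_1}s_j$ of $\mathcal S_j$. In particular, this is true of $\mathcal S_{j-1}$. So Lemma~\ref{l:obs}(ii) gives $n_{j-1}\leq\eta^{-C}K^2n_j$. By (b), $n_J\leq L^{C\eps}$. Since $\eta^{-CJ}\leq L^{C\eps}$, we obtain $n_j\leq L^{2+C\eps}s_j^{-2}$, and (d) follows.\qed

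\section{$M,\,\widetilde M\geq L^{2-C\eps}$}\label{sec:geq}

Let $f_1$ and $f_2$ be Lipschitz functions with values in $[0,1]$. We require that $f_1=1$ on $[0,\frac12]$ and $f_1=0$ beyond $1$, and that $f_2=1$ on $[0,1]$ and $f_2=0$ beyond $2$. Define the position of the bubble by
$$
X=x+\frac{\int(y-x)\mu(y)\,dy}{\max\{1,\int\mu\}},\qquad\mu(y)=f_1\big(w_{s_0}(y)\big)\,f_2\big(|y-x|L^{-1-4\eps}\big).
$$
We always have $|X-x|\leq2L^{1+4\eps}$ and $\Gamma(X)\leq L^C$. A joint translation of $x$ and $A$ translates $X$, so $e^{iP\cdot X}$ shifts $\Pp$ by $P$.

On the event of Proposition~\ref{p1}, $X$ is locally independent of $x$, and $\int\mu\geq s_J^3$. A variation $\delta A$ changes $w_{s_0}$ by at most $C\eta^{-C_0}s_0\|\delta A\|$ in $L^2(dy)$. To first order it changes $\mu$ only on $\Dd_0\setminus\Dd_1$, and this set has volume at most $L^{2+C\eps}$. By Schwarz's inequality,
$$
\|\nabla_AX\|\leq L^{C\eps}\,\frac{L\cdot\sqrt{L^2}}{L^3}.
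$$
Hence every $\Psi$ that satisfies \eqref{weyl} obeys
\begin{equation}\label{GX}
\la\Psi,\Gamma(P\cdot X)\Psi\ra\leq\frac{P^2}{2M_-},\qquad M_-=L^{2-C\eps}.
\end{equation}

Now let $\Psi$ run through a sequence whose joint spectral support for $(H,\Pp)$ shrinks to $(E_0,0)$. The mean of the energies of the two states $e^{\pm iP\cdot X}\Psi$ is $\la H\ra+\la\Gamma(P\cdot X)\ra$. Since $H\geq E(\Pp)$, we obtain
$$
E(P)\leq E_0+\frac{P^2}{2M_-}.
$$
Thus $M\geq M_-$.

For the static mass we superpose these states, as in \cite[Sect.~4]{LS}. Let $f\in C_c^\infty$ be real and normalized, and put $\Psi_a=\kappa^{3/2}f(\kappa(X-a))\Psi$. Then $\int\|\Psi_a\|^2da=1$. By \eqref{ims} and \eqref{GX},
$$
\int\la\Psi_a,\big(H-E_0+\kappa^2V(\kappa(x-a))\big)\Psi_a\ra\,da\leq\Q(\Psi)+\kappa^2\Big(\frac{\|\nabla f\|^2}{2M_-}+\int Vf^2+o(1)\Big)
$$
as $\kappa\to0$. Here we used that $X-x$ is bounded and $V$ is uniformly continuous. The operators on the left are unitarily equivalent for all $a$. Letting first $\Q(\Psi)\to0$ and then $\kappa\to0$, we find $\widetilde M\geq M_-$.

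\section{$M,\,\widetilde M\leq L^{2+C\eps}$}\label{sec:leq}

It is enough to prove the following statement, which concerns a single energy.

\begin{prop}\label{p2}
If $E(P)\leq E_0+L^{-1/2}$, then $|P|<P_0:=L^{3/4+C\eps}$.
\end{prop}

Indeed, for any $P\neq0$ we can use \eqref{sub} with $n=\lceil P_0/|P|\rceil$. This gives
$$
E(P)-E_0\geq\frac{L^{-1/2}}{n^2}\geq\frac{P^2}{2L^{1/2}(P_0^2+P^2)} .
$$
Hence $M\leq L^{1/2}P_0^2$, and the quoted result (3) gives the same bound for $\widetilde M$. So Proposition~\ref{p2} completes the proof of Theorem~\ref{t1}.

\subsection{The cost of a current in field space}

In the $A$-representation the Hamiltonian is not real. The next lemma shows that it nevertheless obeys a diamagnetic inequality there, up to a small error.

\begin{lem}\label{l:bo}
Let $\Phi$ vanish for $x$ outside a ball $\Bb$ of radius $R=L^{1+5\eps}$. For every $\hh$-valued function $\Theta(A)$,
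$$
|\im\la\Theta\Phi,\nabla_A\Phi\ra|^2\leq2\|\Theta\Phi\|^2\big(\Q(\Phi)+L^{-1/2}\|\Phi\|^2\big).
$$
\end{lem}

\begin{proof}
Let $e_0(A)\leq e_1(A)$ be the two lowest Dirichlet eigenvalues of $h=-L^7D^2$ in $\Bb$, with orthonormal eigenfunctions $\psi_0,\psi_1$. Put
$$
H'=H_f+e_0(A),\qquad E_0'=\infspec H' .
$$
Let $\phi(A)$ be the norm of $\Phi$ in $L^2(dx)$, and let $\mathcal J=\im\int\overline\Phi\,\nabla_A\Phi\,dx$. Pointwise in $A$,
$$
\|\nabla_A\phi\|^2+\|\mathcal J\|^2/\phi^2\leq\int\|\nabla_A\Phi\|^2dx .
$$
Hence $\frac12\int\|\mathcal J\|^2/\phi^2\leq\la\Phi,(H-E_0')\Phi\ra$. By Schwarz's inequality, it remains to show that $E_0'\geq E_0-L^{-1/2}$.

Split the space of fields into three overlapping regions:
\begin{itemize}
\item[(I)] $e_0\geq E_0+L^5$;
\item[(II)] $e_0\leq E_0+2L^5$ and $e_1-e_0\geq L^{4.9}$;
\item[(III)] $e_0\leq E_0+2L^5$ and $e_1-e_0\leq2L^{4.9}$.
\end{itemize}
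If $e_i\leq CL^5$, then $\|D\psi_i\|\leq C/L$, and the diamagnetic bound on the heat kernel gives $\|\psi_i\|_\infty\leq CL^{-3/2}$. Hence $\|\nabla_Ae_i\|\leq CL^{9/2}$, and the partition costs $CL^{-4/5}$. We shall show that $H'\geq E_0-CL^{-4/5}$ on states supported in (I) or (II), and that $H'\geq E_0'+1$ on states supported in (III). Together these imply $E_0'\geq E_0-CL^{-4/5}$. The bound in (I) is clear.

In (II), let $\pi(A)$ be the projection onto $\psi_0$. The reduced resolvent is bounded by $CL^{1/10}(h+L^5)^{-1}$. By the diamagnetic inequality, $(h+L^5)^{-2}(y,y)\leq CL^{-13}$. First order perturbation theory, summed over a basis of $\hh$, therefore gives
$$
\|\nabla_A\pi\|_2^2\leq CL^{14}L^{1/5}L^{-13}\|D\psi_0\|^2\leq CL^{-4/5}.
$$
For $\phi$ supported in (II), regard $\phi\pi$ as a vector in $L^2(\R^3)\otimes\F\otimes L^2(\R^3)$. Its energy for $H\otimes1$ is $\la\phi,(H'+\frac12\|\nabla_A\pi\|_2^2)\phi\ra$. This is at least $E_0\|\phi\|^2$, which gives the bound in (II).

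In (III), suppose that a normalized $\phi$ has $\la H'\ra\leq E_0'+1$. By \eqref{ring} and Schwarz's inequality,
\begin{equation}\label{many}
\int_\Bb d^{-2}\geq\|\psi_0\|_1^2\Big/\int d^2|\psi_0|^2\geq cL^5 .
\end{equation}
Cover $\Bb$ by $C(R/s)^3$ balls $\Bb_s(y_i)$, with $s=L^{0.99}$ and with bounded overlap of the doubled balls. Let $m_i(A)$ be the minimum of $\int_{\Bb_{2s}(y_i)}|\psi|^2$ over unit vectors $\psi$ in the span of $\psi_0,\psi_1$. The $2\times2$ matrix $\overline{\psi_a}\psi_b$ has rank at most one at each point, and its gradient has $L^1$ norm at most $C/L$. Poincar\'e's inequality in $L^1$ thus gives $\sum_im_i\leq Cs/L$.

Now repeat the proof of \eqref{hardy} for $H'$. The bound $H'-E_0'\geq\El(g)-\frac12\|g\|^2$ holds as before. After the Gaussian field has been added to $A$, estimate $e_0$ by using the minimizer in $m_i(A)$ as a trial function. This costs an extra $2L^{4.9}$. The result is
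$$
\Big\la\int_{\Bb_s(y_i)}d^{-2}\Big\ra\leq C\big(L^{4.9}+s^{3/2}L^{7/2}\la m_i\ra^{1/2}\big).
$$
The sum over $i$ is at most $L^{4.93+C\eps}+L^{4.995+C\eps}$. For small $\eps$ this contradicts \eqref{many}.
\end{proof}

\subsection{Proof of Proposition~\ref{p2}}

Let $P$ point in the first coordinate direction, and put $E'=E(P)$. Choose a normalized $\Psi$ in the spectral subspace where $|H-E'|$ and $|\Pp-P|$ are at most $e^{-2L}$. By \eqref{Bf}, $|\la p\ra|\leq\|D\Psi\|+|\la A(x)\ra|\leq C$. So we have to bound the field momentum. For any state its first component is
$$
\im\la\nabla_A\Phi,\mathcal R\nabla_A\Phi\ra,\qquad\mathcal R=\partial_1/2\omega .
$$

We cut $\Psi$ into the wave packets $\Phi_n=\chi(X/L-n)\Psi$, $n\in\mathbb Z^3$, where $\chi\in C_c^\infty$ and $\sum_n\chi(\cdot-n)^2=1$. Their field momenta add up to that of $\Psi$, and Lemma~\ref{l:bo} applies to each of them. By \eqref{GX} the cost of the partition is at most $L^{-4+C\eps}$, so $\sum_n\Q(\Phi_n)\leq2L^{-1/2}$.

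It therefore suffices to write the total field momentum, up to an error $O(L^{3/4})$, as $\sum_n\im\la\Theta_n\Phi_n,\nabla_A\Phi_n\ra$, with
\begin{equation}\label{goal}
\sum_n\|\Theta_n\Phi_n\|^2\leq L^{2+C\eps}.
\end{equation}

On $|k|\leq1$ write $1=\sum_\alpha\Pi_\alpha(k)^2+\Pi_*(k)^2$, with $O(\ln L)$ radial functions. Each $\Pi_\alpha$ is smooth on a scale $\delta_\alpha$. It is supported either where $|k|$ is comparable to $\delta_\alpha\geq L^{-1/3}$, or where $1-|k|$ is comparable to $\delta_\alpha\geq L^{-1+10\eps}$. The remainder $\Pi_*$ is supported where $|k|\leq CL^{-1/3}$ or $1-|k|\leq CL^{-1+10\eps}$. We treat each term separately.

\smallskip
\emph{Step 1: there are no photons away from the bubble.} Differentiation gives the pull-through identity
\begin{equation}\label{pull}
(H-E'+\omega)\nabla_A\Psi=-2iL^7\,\Pi(\cdot-x)D\Psi+\nabla_A(H-E')\Psi,
\end{equation}
where $\Pi(\cdot)$ is the kernel of the projection onto $\hh$. By the quoted result (1), it holds in the sense of forms. The last term is negligible. Pairing \eqref{pull} with $\nabla_A\Psi$ gives $\|H_f\Psi\|\leq L^C$. By Schwarz's inequality, events of negligible probability can thus be ignored in expectations that are quadratic in $B$.

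Fix $\alpha$. Let $s=s_i$ be the first scale that exceeds $L^\eps/\delta_\alpha$, and put $r=L^{4\eps}s$. The kernel of $\Pi_\alpha$ is negligible, and decays rapidly, beyond the distance $s$. Define
$$
q(y)=\inf_z\big(w_s(z)+|z-y|/r\big).
$$
By Proposition~\ref{p1}(a) and (c), $q(x)\leq1/5$ w.o.p. By \eqref{stat}, the norm of $D\Psi$ on $\{q(x)\geq2/5\}$ is then negligible as well.

Let $F(y)$ be the function of $\max\{q(y),|y-x|L^{-5}\}$ that rises linearly from $0$ at $1/2$ to $20\ln L$ at $3/4$ and is constant elsewhere. Apply $\Pi_\alpha$ to \eqref{pull}. By what was just said, the right side multiplied by $e^F$ has norm at most $L^7$.

Let $\omega_\alpha\geq cL^{-1/3}$ be the minimum of $\omega$ on the support of $\Pi_\alpha$. Off this support we modify $\omega$ so that it is everywhere comparable to $\omega_\alpha$, smooth on that scale, and constant for $|k|\geq C\omega_\alpha$. By \eqref{lipw}, $\Gamma(F)=o(\omega_\alpha)$. Also $|\nabla_yF|\leq L^{-\eps}\omega_\alpha$. The operator $\re(e^F\omega e^{-F})-\omega$ has the kernel $\check\omega(y-y')[\cosh(F(y)-F(y'))-1]$, and its norm is $o(\omega_\alpha)$ by Schur's test. Since $H-E'\geq-L^{-1/2}$, we obtain
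$$
\re e^F(H-E'+\omega)e^{-F}\geq c\,\omega_\alpha,\qquad\text{and hence}\qquad\|e^F\Pi_\alpha\nabla_A\Psi\|\leq L^8 .
$$

Let $g(y)$ be a Lipschitz function of $q(y)$, equal to $1$ for $q\leq3/4$ and to $0$ for $q\geq1$. For the packet $\Phi_n$ we restrict $g$ to $|y-nL|\leq2L^5$. Note that $g$ depends on $A$ but not on $x$. The last bound and the cost of the partition give
$$
\sum_n\|(1-g)\Pi_\alpha\nabla_A\Phi_n\|^2\leq L^{-4+C\eps}.
$$
Since $\sum_n\|\nabla_A\Phi_n\|^2\leq CL^5$, we can insert $g$ in $\im\la\Pi_\alpha\nabla_A\Phi_n,\mathcal R\Pi_\alpha\nabla_A\Phi_n\ra$ with a total error $L^{1/2+C\eps}$.

\smallskip
\emph{Step 2: the wall and the interior.} Let $f_y\in\hh$ and $f_y'\in\hh$ be the rows at $y$ of the kernels of $\Pi_\alpha$ and $\mathcal R\Pi_\alpha$. We suppress the vector index. Their squared norms are at most $C\delta_\alpha$. The adjoint of the directional derivative $\partial_f$ is $\partial_f^*=2A(\omega f)-\partial_f$. We integrate by parts in field space. The second derivatives cancel, and we get
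$$
\im\int\la g(y)\,\partial_{f_y}\Phi_n,\partial_{f'_y}\Phi_n\ra\,dy=\im\la\Theta\Phi_n,\nabla_A\Phi_n\ra,
$$
$$
\Theta=\frac12\int\Big(\big(\partial^*_{f_y}g(y)\big)f_y'-\big(\partial^*_{f'_y}g(y)\big)f_y\Big)dy .
$$
Since $\Pi_\alpha$ and $\mathcal R$ are bounded,
\begin{equation}\label{Th}
\|\Theta\|^2\leq C\int\Big(g(y)^2A(\omega f_y)^2+|\partial_{f_y}g(y)|^2\Big)dy+(\text{the same with }f').
\end{equation}
Here $A(\omega f)=B(\omega^{-1}\curl f)$. The argument that gave $\G_0$ therefore shows that, w.o.p., the integrand is everywhere at most $C\eta^{-2}\delta_\alpha$.

Let $s_j$ be the first scale that exceeds $r$. A point of the support of $g$ that is not in $\Dd_j$ lies within $r$ of $\Dd_0\setminus\Dd_j$. By Proposition~\ref{p1}(d), these points fill a volume of at most $L^{2+C\eps}/\delta_\alpha$. Their contribution to \eqref{Th} is thus at most $L^{2+C\eps}$.

On $\Dd_j$ we have $\nabla_Ag=0$. There we can also replace $B$ by its restriction to $\Dd_0$, with an error of negligible mean square, because $\Bb_r(y)\subset\Dd_0$. By $L^2$ boundedness and Proposition~\ref{p1}, the contribution of $\Dd_j$ is at most a constant times
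$$
\int_{\Dd_0}|B|^2\leq\sum_{l<J}s_l^{-2}|\Dd_l\setminus\Dd_{l+1}|+s_J^{-2}|\Dd_J|\leq L^{2+C\eps}.
$$
So these terms satisfy \eqref{goal}.

\smallskip
\emph{Step 3: the remaining modes.} Only $L^{2+C\eps}$ of these modes are appreciably coupled to an electron in a ball of radius $L^{1+5\eps}$. We take one packet, normalize it, and center its ball at the origin.

Let $Q$ be a real projection in the one-photon space. If we replace the modes in the range of $1-Q$ by their vacuum, we get a mixed state with field energy $\la d\Gamma(Q\omega Q)\ra$. Let $G_x$ be the one-photon coupling function of $A(x)$, and suppose that $\|\omega^{-1/2}(1-Q)G_x\|\leq CL^{-10}$ for $x$ in the ball. The standard bound on field operators by $(H_f+1)^{1/2}$ then shows that the kinetic energy rises by at most $\Q+1$. Since the new state has energy at least $E_0$,
\begin{equation}\label{vac}
\la d\Gamma(\omega-Q\omega Q)\ra\leq2(\Q+1).
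\end{equation}
In particular, the photons with $|k|\leq L^{-20}$ carry a momentum of at most $2(\Q+1)$.

Divide the rest of the support of $\Pi_*$ into $O(\ln L)$ shells, on each of which $\bar\omega\leq\omega\leq1.1\,\bar\omega$ for some $\bar\omega$. A shell meets at most $L^{2+C\eps}$ cubes of side $L^{-1-6\eps}$. On each cube we approximate $e^{-ikx}$ by a Taylor polynomial of bounded degree. This gives a space $\mathcal V$ of functions on the shell, invariant under complex conjugation in position space and of dimension at most $L^{2+C\eps}$. It contains the restrictions of all the $G_x$ to the shell, up to an error $L^{-100}$.

Within the shell, let $Q_l$ project onto $\mathcal V+\omega\mathcal V+\dots+\omega^l\mathcal V$. Let $Q_l^\perp$ be the complementary projection in the shell, and put $N_l=\la d\Gamma(Q_l^\perp)\ra$. Since
$$
Q_l^\perp\omega Q_l=Q_l^\perp(\omega-\bar\omega)(Q_l-Q_{l-1}),
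$$
inequality \eqref{vac} with $Q=1-Q_l^\perp$ gives $\bar\omega N_l\leq2(\Q+1)+\frac15\bar\omega N_{l-1}$. As $\bar\omega N_0\leq E_0+\Q$, we reach $\bar\omega N_l\leq C(\Q+1)$ after $l=O(\ln L)$ steps.

Let $T$ be the restriction of $\mathcal R\Pi_*^2$ to the shell, and put $\hat Q=\omega^{-1/2}Q_l^\perp\omega^{1/2}$. The part $\hat QT\hat Q^*$ of $T$ contributes a momentum of at most $C\bar\omega N_l\leq C(\Q+1)$. The remainder $T'=T-\hat QT\hat Q^*$ is real, antisymmetric and bounded, and it has rank at most $L^{2+C\eps}$. The integration by parts of Step 2 turns its contribution into $\im\la\Theta\Phi,\nabla_A\Phi\ra$ with $\Theta=-T'\omega A$. By \eqref{Bf}, $\|\Theta\Phi\|^2\leq L^{2+C\eps}(\Q+1)$.

Summing over the shells and the packets, we obtain \eqref{goal}, with an additional error $O(\ln L)$. This proves Proposition~\ref{p2}.\qed

\section{Outlook and Open Problems}\label{sec:end}

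Theorem~\ref{t1} gives the exponent but not the prefactor. We close with four questions.

$\bullet$ Does $M/(\Lambda L^2)$ converge? A limit would be the area of the bubble of \cite{BH} times the mass per unit area of a flat wall. In Section~\ref{sec:leq} every dyadic shell near $|k|=\Lambda$ contributes equally to the bound, so the sharp cutoff might instead produce a logarithm.

$\bullet$ Is the exponent the same for a smooth cutoff? There are then weakly coupled modes throughout the interior of the bubble, and the count in Section~\ref{sec:leq} would have to be refined.

$\bullet$ What is the exponent for an electron with spin? The identity \eqref{mod}, on which both of our bounds rest, fails in that case.

$\bullet$ Over what range of momenta is $E(P)-E(0)$ comparable to $P^2/2M$? Proposition~\ref{p2} reaches only $|P|\approx L^{3/4}$. One expects the parabola to persist until the bubble moves at a fixed fraction of the speed of light.

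\end{document}
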